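\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}_{L/K}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\CL}{Cl}
\DeclareMathOperator{\val}{val}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries On the negative Pell equation over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field with a real place, or more generally one in which $-1$ is not a sum of two squares. Among the quadratic extensions of $K$ that contain an element of norm $-1$, we determine the density of those that contain a unit of norm $-1$. It depends only on the number $\rho$ of archimedean places of $K$, and is about $58.1\%$, $77.5\%$ and $88.2\%$ for $\rho=1,2,3$. The case $K=\Q$ is Stevenhagen's conjecture, a theorem of Koymans and Pagano, of which we obtain a new proof. We also find the joint distribution of the group of norms of units and the $2$-class group modulo invariant ideals.
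\end{abstract}

\tableofcontents

\section{Introduction}
Let $L/K$ be a quadratic extension of number fields. The negative Pell equation for $L/K$ is
\begin{equation}\label{ePell}
\Nm(\varepsilon)=-1,\qquad \varepsilon\in\OO_L.
\end{equation}
Hasse's norm theorem decides whether there is a solution in $L$. The existence of an integral solution is a global question, which involves the entire $2$-part of the class group. Let $\DD_K(N)$ be the set of quadratic extensions $L/K$ with $-1\in\Nm(L^*)$ whose relative discriminant has norm at most $N$, and let $\DD_K^-(N)$ be the subset where \eqref{ePell} is solvable.

Stevenhagen \cite{St} conjectured that
\[
\lim_{N\to\infty}\frac{|\DD_\Q^-(N)|}{|\DD_\Q(N)|}=1-\prod_{j\geq1}(1+2^{-j})^{-1}=0.58057\ldots.
\]
Fouvry and Kl\"uners \cite{FK2,FK3} confined the lower and upper densities between $52.4\%$ and $2/3$. Chan, Koymans, Milovic and Pagano \cite{CKMP} raised the lower bound to $53.8\%$ by adapting Smith's method to the $8$-rank in this family, and Koymans and Pagano \cite{KP} then proved the conjecture. All of these results concern $K=\Q$. For a base field not containing $\sqrt{-1}$, Smith \cite{Sm1,Sm2} found the distribution of $2$-class groups in the family of all quadratic extensions, in which $\DD_K$ has density zero. Bartel and Morgan \cite{BM} have studied $2$-Selmer groups of abelian varieties in analogous thin families.

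We solve the problem over every number field with a real place. For integers $e,n\geq0$ put
\[
\pi_e(n):=\frac{2^{-en}}{\prod_{i=1}^n(2^i-1)}\prod_{j>e}(1+2^{-j})^{-1}.
\]
By an identity of Euler, $\pi_e$ is a probability distribution on $\Z_{\geq0}$.

\begin{theorem}\label{Thm1}
Let $K$ be a number field in which $-1$ is not a sum of two squares, and let $\rho$ be its number of archimedean places. Then
\[
\lim_{N\to\infty}\frac{|\DD_K^-(N)|}{|\DD_K(N)|}=\sum_{n\geq0}\pi_{\rho-1}(n)\,\frac{2^\rho-1}{2^{n+\rho}-1}.
\]
\end{theorem}

For $\rho=1,2,3$ the limit is $0.5805\ldots$, $0.7748\ldots$ and $0.8819\ldots$. It does not depend on the class group of $K$, on the signs of its units, or on the splitting of $2$.

We prove more. Let $K$ be any number field with $\sqrt{-1}\notin K$, and put $E:=\OO_K^*/\OO_K^{*2}$, a space of dimension $\rho$ over $\FF_2$. Fix a subgroup $U\subseteq E$ containing $-1$. For each $v\mid2\infty$ fix a quadratic \'etale $K_v$-algebra $L_v$ from which every element of $U$ is a norm. Let $\DD$ be the family of quadratic extensions $L/K$ with these completions and with $U\subseteq\Nm(L^*)$, ordered by the norm of the discriminant. We impose the following condition.
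\begin{itemize}
\item[$(*)$] There is no totally positive $u\neq1$ in $U$ such that, for every $v\mid2$, the field $K_v(\sqrt u)$ lies in $L_v$ if $L_v$ is a field, and is unramified over $K_v$ otherwise.
\end{itemize}
For instance, $(*)$ always holds if $K$ is totally real with units of all signatures. For $L\in\DD$ let $\mathcal N(L)$ be the image of $\Nm(\OO_L^*)$ in $E$. Let $\mathcal A(L)$ be the $2$-part of the quotient of $\CL(L)$ by the classes of the $\Gal(L/K)$-invariant ideals. For $K=\Q$ this is isomorphic to the $2$-part of $2\CL^+(L)$.

\begin{theorem}\label{Thm2}
Assume $(*)$ and put $e:=\rho-\dim U$. Draw $n$ from $\pi_e$, fix an embedding $U\subseteq\FF_2^{n+\rho}$, and let $\mathbf A$ be a Haar-random $(n+\rho)\times n$ matrix over $\Z_2$. As $L$ runs through $\DD$, the pair $(\mathcal A(L),\mathcal N(L))$ has the same limiting distribution as
\[
\Big(\big(\Z_2^{n+\rho}/2\mathbf A\Z_2^n\big)_{\mathrm{tors}},\ \ U\cap\{\lambda\bmod2:\lambda\in\Z_2^{n+\rho},\ \lambda\mathbf A=0\}\Big).
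\]
In particular, a given $j$-dimensional subspace of $U$ consists of norms of units with density
\[
\sum_{n\geq0}\pi_e(n)\prod_{i=0}^{j-1}\frac{2^\rho-2^i}{2^{n+\rho}-2^i}.
\]
\end{theorem}

For example, among the quadratic extensions of $\Q(\sqrt5)$ from which every unit is a norm, the density of those in which every unit is the norm of a unit is $0.4834\ldots$. We do not treat the families that violate $(*)$. Thus, if $-1$ is a sum of two squares but not a square in $K$, we find the density for \eqref{ePell} only for the completions at $2$ that satisfy $(*)$.

The main difficulty, identified in \cite{CKMP}, is that the first Artin pairing is symmetric in these families. The higher pairings must therefore be controlled on the diagonal and at the fixed classes in $U$. Over $\Q$ this is done in \cite{KP} by means of a higher R\'edei reciprocity law, the vanishing of an involution spin, and reflection principles on cubes one dimension smaller than Smith's. Theorem~\ref{tRefl} below is modelled on those results, but its proof is different.

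We lift the Frobenius elements to a free pro-$2$ group. Both $\mathcal A(L)$ and $\mathcal N(L)$ can then be read off from one matrix, whose entries are power series in the Magnus coefficients of the lifts. For class groups of cyclic extensions of $\Q$ this point of view is due to Morishita \cite{Mo1,Mo2}. Magnus coefficients are always defined, so no governing fields have to be constructed, and all the reciprocity we need follows from a single identity among the local relations. We choose the lifts at random, which lets us apply the Chebotarev density theorem in the free group. Terms of lower order are removed by repeated use of the Cauchy--Schwarz inequality. This last technique is used by Koymans, Pagano and Shusterman \cite{KPS}, who credit its higher-dimensional form to Smith.

\section{Algebraic results}
We identify $K^*/K^{*2}$ with $\Hom(G_K,\FF_2)$ and write it additively, and we do the same locally. The class of $-1$ is denoted by $\iota$. Hilbert symbols take values in $\FF_2$, so that $(a,a)_v=(\iota,a)_v$. We write $|\cdot|$ for the absolute norm of an ideal and $\kappa$ for the $2$-adic cyclotomic character. Local duality and the Poitou--Tate sequence are used as in \cite[Chapters VII and VIII]{NSW}.

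\subsection{Selmer groups and units}
Let $L=K(\sqrt d)\in\DD$, and let $\chi:G_K\to\{\pm1\}$ be its character. All archimedean places split in $L$. For a place $v$ define $V_v\subseteq K_v^*/K_v^{*2}$ to be $\langle d\rangle$ if $v$ does not split, the group of unramified characters if $v$ is finite and splits, and $0$ if $v$ is archimedean. Let $W_v$ be the orthogonal complement of $V_v$. In the three cases it consists of the norms, of the classes of even valuation, and of all classes. Since $(d,d)_v=(\iota,d)_v=0$, we have $V_v\subseteq W_v$.

Let $V\subseteq W\subseteq K^*/K^{*2}$ be the subgroups defined by these local conditions. Then $d\in V$ and $U\subseteq W$, and $(*)$ gives $U\cap V=0$.

Let $\OO^1$ be the group of units of $L$ of norm $1$. By Hilbert 90 each $\varepsilon\in\OO^1$ is of the form $\beta/\bar\beta$. Let $\Lambda\subseteq K^*/K^{*2}$ be the image of the homomorphism $\varepsilon\mapsto\Nm\beta$.

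\begin{lemma}\label{lUnits}
The space $\Lambda$ has dimension $\rho+1$ and contains $d+\iota$, and $\Lambda\cap E=\mathcal N(L)$.
\end{lemma}

\begin{proof}
Suppose that $\Nm\beta=uc^2$ with $u\in\OO_K^*$ and $c\in K^*$. Then $\beta/c$ has norm $u$ and square $u\varepsilon$, so it is a unit. This proves $\Lambda\cap E\subseteq\mathcal N(L)$, and the reverse inclusion is clear. Taking $u=1$ shows that $\Lambda\cong\OO^1/(\OO^1)^2$. The group $\OO^1$ has rank $(2\rho-1)-(\rho-1)=\rho$ and cyclic torsion of even order. Finally, $\beta=\sqrt d$ gives the class $d+\iota$.
\end{proof}

\subsection{A presentation of the Galois group}
Fix a finite set of places $S$, containing those above $2\infty$, such that the ring of $S$-integers is principal. After splitting $\DD$ into finitely many subfamilies, we may assume that $L_v$ is prescribed for every $v\in S$. Implied constants may depend on $K$ and $S$, and on the integers $k$ and $k_0$ introduced later.

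For a finite set $\Sigma\supseteq S$, the group $H_\Sigma$ of $\Sigma$-units modulo squares is the group of quadratic characters unramified outside $\Sigma$. It has dimension $|\Sigma|$, and by class field theory
\begin{equation}\label{eLag}
H_\Sigma\text{ embeds in }\textstyle\bigoplus_{v\in\Sigma}K_v^*/K_v^{*2}\text{ as its own orthogonal complement.}
\end{equation}
Let $\Gamma$ be the Galois group dual to $H_S$, and let $\Gamma_U\subseteq\Gamma$ be the annihilator of $U$. By \eqref{eLag} we can fix a set $\mathfrak S$ of elements of the decomposition groups at $S$ that maps to a basis of $\Gamma$.

For a prime $p\notin S$ let $\sigma_p\in\Gamma$ be its Frobenius. We call $p$ \emph{admissible} if $\sigma_p\in\Gamma_U$, and \emph{neutral} if $\sigma_p=0$. Admissible primes satisfy $|p|\equiv1\bmod4$. Let $\psi_p\in H_{S\cup\{p\}}$ be the unique character that ramifies at $p$ and vanishes on $\mathfrak S$.

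The tuples in $\bigoplus_{v\in S}K_v^*/K_v^{*2}$ that vanish on $\mathfrak S$ form a complement to $H_S$, which \eqref{eLag} identifies with $\Gamma$. By Hilbert reciprocity, the localization of $\psi_p$ corresponds to $\sigma_p$. In particular $\psi_p$ is locally trivial at $S$ if $p$ is neutral. Write the prescribed tuple $(d)_{v\in S}$ as $d_S+\sigma_0$ with $d_S\in H_S$ and $\sigma_0\in\Gamma$. Then $\sigma_0\in\Gamma_U$, and by the Hasse norm theorem $\DD$ consists of the nonzero characters
\begin{equation}\label{eFam}
d=d_S+\sum_{p\mid\dd}\psi_p,
\end{equation}
where $\dd$ is a squarefree product of admissible primes with $\sum_{p\mid\dd}\sigma_p=\sigma_0$. The norm of the discriminant is a constant multiple of $|\dd|$. We identify $L$ with $\dd$ and assume $\dd\neq(1)$.

Now let $\Sigma$ consist of $S$ and finitely many admissible primes. Let $G$ be the Galois group of the maximal pro-$2$ extension of $K$ unramified outside $\Sigma$. For each non-complex $v\in\Sigma$, the maximal pro-$2$ quotient of $G_{K_v}$ has a minimal presentation by a free pro-$2$ group $F_v$ with one relation $r_v$. Complex places are ignored from now on. For $p\notin S$ we take as generators an inertia generator $\tau_p$ and a Frobenius element $\phi_p$ with $\psi_p(\phi_p)=0$. Then
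\[
r_p=\phi_p\tau_p\phi_p^{-1}\tau_p^{-|p|},\qquad (a,b)_p=a(\tau_p)b(\phi_p)+a(\phi_p)b(\tau_p).
\]
Choose a decomposition group at each $p\in\Sigma\setminus S$. Then $\mathfrak S$ and the $\tau_p$ form a minimal set of generators of $G$. Let $F$ be the free pro-$2$ group on this set and let $R$ be the kernel of $F\to G$. Lift each map $F_v\to G$ to a map $F_v\to F$, sending $\tau_p$ to $\tau_p$. We call these choices of decomposition groups and lifts a \emph{marking} of $\Sigma$. Elements of $F_v$ and their images in $F$ are denoted by the same letter.

\begin{lemma}\label{lIdent}
The $r_v$ generate $R$ as a closed normal subgroup. Every open normal subgroup of $F$ contains a finite product $\prod_jg_jr_{v_j}g_j^{-1}$ in which each $v$ occurs an odd number of times.
\end{lemma}

\begin{proof}
Transgression identifies $\Hom(R/R^2[R,F],\FF_2)$ with $H^2(G,\FF_2)$, and evaluation at $r_v$ corresponds to the local invariant at $v$; see \cite[Section 3.9]{NSW}. As the ring of $\Sigma$-integers is principal, $H^2(G,\FF_2)$ injects into its Brauer group. A Brauer class with trivial invariants is trivial, which gives the first claim. The invariants of a Brauer class sum to zero, so $\prod_vr_v\in R^2[R,F]$. In a finite quotient of $F$, each element of $R^2[R,F]$ is a product of conjugates of the $r_v^{\pm1}$ in which every $v$ occurs an even number of times, and $r_v^{-1}$ is an odd positive power of $r_v$.
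\end{proof}

\subsection{The Artin pairings}
For a character $\theta$, a \emph{$\theta$-cocycle} is a continuous function $y$ with $y(gh)=y(g)+\theta(g)y(h)$. On a free group its values on the generators are arbitrary. Suppose that $\Sigma$ contains $\Sigma_L:=S\cup\{p\mid\dd\}$. Let $Y$ be the module of $\Z_2$-valued $\chi$-cocycles on $F$ that vanish on $\tau_p$ for all $p\nmid\dd$, and let $Y_v$ be the module of $\chi$-cocycles on $F_v$. These modules are free, with $Y/2Y=H_{\Sigma_L}$ and $Y_v/2Y_v=K_v^*/K_v^{*2}$.

Let $Z_v\subseteq Y_v$ be the span of $(1-\chi)/2$ if $v$ does not split, the module of unramified homomorphisms if $v$ is finite and splits, and $0$ if $v$ is real. It is a direct summand that reduces to $V_v$. Restriction defines a map
\[
M:Y\longrightarrow Y':=\bigoplus_{v\in\Sigma_L}Y_v/Z_v.
\]
We think of $M$ as a matrix and of linear forms on $Y'$ as row vectors.

\begin{prop}\label{pMatrix}
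\begin{enumerate}
\item We have $\operatorname{rank}Y'=\operatorname{rank}Y+\rho$. The matrix $M\bmod2$ has right kernel $V$ and left kernel $W$.
\item The left kernel of $M$ reduces to $\Lambda$, and the right kernel is spanned by $(1-\chi)/2$.
\item The torsion subgroup of the cokernel of $M$ is isomorphic to $\mathcal A(L)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The rank of $Y_v/Z_v$ is $1+[K_v:\Q_2]$ for $v\mid2$, and $1$ for odd or real $v$. This gives the difference in ranks. The right kernel modulo $2$ is $V$ by definition. The Hilbert symbols identify the dual of $Y'/2Y'$ with $\bigoplus W_v$, so the left kernel is $W$ by \eqref{eLag}.

(ii) Let $\lambda=(\lambda_v)$ satisfy $\lambda M=0$. Tensor with $\Q_2/\Z_2$ and restrict $\lambda_v$ to the cocycles that factor through the local Galois group. We get a character of $H^1(K_v,\Q_2/\Z_2(\chi))$, which kills the unramified classes if $v$ is finite and splits. By local duality it is an element of $H^1(K_v,\Z_2(\kappa\chi))$, the pro-$2$ completion of the norm one group of $L_v$, and at finite places it has valuation zero.

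The sum of the $\lambda_v$ kills all global classes unramified outside $\Sigma_L$. By the Poitou--Tate sequence and Kummer theory, our local elements come from a norm one element of $\OO_{L,\Sigma_L}^*\otimes\Z_2$, and hence from $\OO^1\otimes\Z_2$. The Kummer class of $\varepsilon=\beta/\bar\beta$ reduces modulo $2$ to $\Nm\beta$, because $\beta/\sqrt{\Nm\beta}$ is a square root of $\varepsilon$ in the norm one torus. Therefore $\lambda\bmod2\in\Lambda$.

On the other hand, $M$ kills $(1-\chi)/2$, so the left kernel is a direct summand of rank at least $\rho+1=\dim\Lambda$. Both assertions follow.

(iii) A cocycle in the kernel of $M\otimes\Q_2/\Z_2$ kills every $r_v$, so it factors through $G$. Its restriction $f$ to $G_L$ is an everywhere unramified character. It vanishes on the primes above non-split places, and conjugation sends $f$ to $-f$. Thus $f$ is a character of $\mathcal A(L)$.

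Conversely, conjugation acts by $-1$ on any character $f$ of $\mathcal A(L)$. The field cut out by $f$ is then dihedral over $K$, a splitting being given by inertia at a prime dividing $\dd$. So $f$ extends to a cocycle. Since $H^1(\{\pm1\},\Q_2/\Z_2(\chi))=0$, this cocycle is unique up to coboundaries and is a coboundary at each non-split place. It therefore lies in the kernel. Hence $\mathcal A(L)$ is dual to the kernel of $M\otimes\Q_2/\Z_2$ modulo coboundaries, and by (ii) the coboundaries form the divisible part of this kernel.
\end{proof}

For $k\geq1$ let $V_k\subseteq V$ be the reduction of $\{y:My\equiv0\bmod2^k\}$, and let $W_k\subseteq W$ be the reduction of $\{\lambda:\lambda M\equiv0\bmod2^k\}$. The \emph{Artin pairing} is
\[
\langle\ ,\ \rangle_k:W_k\times V_k\to\FF_2,\qquad(\lambda,y)\mapsto2^{-k}\lambda My\bmod2.
\]
The Smith normal form shows that it is well defined, with kernels $W_{k+1}$ and $V_{k+1}$. By Proposition~\ref{pMatrix}, the $2^k$-rank of $\mathcal A(L)$ is $\dim V_k-1$, and $W_k=\Lambda$ as soon as $V_k=\langle d\rangle$.

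\subsection{A reciprocity law}
Fix $k\geq1$. Choose the product in Lemma~\ref{lIdent} so that it dies in every quotient of $F$ of order at most a large constant depending on $k$. This is possible because $F$ is finitely generated. We extend characters and cocycles linearly to $\Z_2[F]$.

\begin{prop}\label{pRec}
There are $n_v\in\Z_2^*$ and $\ell_v,Q_{vw}\in\Z_2[F]$, for $v,w\in\Sigma$, with the following property. Let $A$ be a local $\Z_2$-algebra of order $O(1)$ with residue field $\FF_2$, and let $\theta:F\to A^*$ be a character that kills every $r_v$. For each $\kappa\theta^{-1}$-cocycle $x$ and each $\theta$-cocycle $y$ on $F$ we have
\begin{equation}\label{eRec}
\sum_vn_v\omega_v(x,y)+\sum_v\big(x(\ell_v)y(r_v)-y(\ell_v)x(r_v)\big)+\sum_{v,w}\theta(Q_{vw})x(r_v)y(r_w)=0.
\end{equation}
Here $\omega_v$ is a bilinear form in the values of $x$ and $y$ on the generators of $F_v$. Its coefficients depend only on $v$ and $\theta|_{F_v}$, and modulo the maximal ideal it is the Hilbert symbol. A prime $p$ with $\theta(\tau_p)=1$ and $x(\tau_p)=y(\tau_p)=0$ contributes nothing.
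\end{prop}

\begin{proof}
There is a unique function $z$, vanishing on the generators of $F$, such that
\[
g\mapsto\begin{pmatrix}\kappa(g)&\theta(g)x(g)&z(g)\\0&\theta(g)&y(g)\\0&0&1\end{pmatrix}
\]
is a homomorphism. Put $\omega_v(x,y):=z(r_v)$. This is a bilinear form as described, plus the value at $r_v$ of the $\kappa$-cocycle on $F_v$ that agrees with $z$ on the generators. The latter value is zero. Indeed, $H^1(K_v,\mu_{2^n})\to H^1(K_v,\mu_2)$ is onto for all $n$, so by Nakayama's lemma every $\kappa$-cocycle on $F_v$ factors through the local Galois group. Over $\FF_2$, the value $z(r_v)$ is the obstruction to lifting $(x,y)$ to a Heisenberg representation of $G_{K_v}$, which is the Hilbert symbol.

If $\kappa(r)=\theta(r)=1$, then matrix multiplication gives
\begin{equation}\label{eConj}
z(grg^{-1})=\kappa(g)z(r)+\theta(g)x(g)y(r)-\kappa\theta^{-1}(g)y(g)x(r),
\end{equation}
together with $x(grg^{-1})=\kappa\theta^{-1}(g)x(r)$ and $y(grg^{-1})=\theta(g)y(r)$. For two such elements we have $z(rr')=z(r)+z(r')+x(r)y(r')$. Note also that $\theta(g)x(g)=-\kappa(g)x(g^{-1})$ and $\theta^{-1}(g)y(g)=-y(g^{-1})$. Evaluating $z$ on the product of Lemma~\ref{lIdent} now gives \eqref{eRec} with
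\[
n_v=\sum_{v_j=v}\kappa(g_j),\qquad \ell_v=-\sum_{v_j=v}\kappa(g_j)g_j^{-1},\qquad Q_{vw}=\sum_{\substack{j<j'\\v_j=v,\ v_{j'}=w}}\kappa(g_j)g_j^{-1}g_{j'}.
\]
In the situation of the last assertion, $\tau_p$ and hence $r_p$ map to the identity matrix.
\end{proof}

We shall also use the formula
\begin{equation}\label{eRel}
y(r_p)=(1-\theta(\tau_p))y(\phi_p)+\Big(\theta(\phi_p)-\sum_{0\leq j<|p|}\theta(\tau_p)^j\Big)y(\tau_p).
\end{equation}
For $p\mid\dd$ put $\beta_p(a):=(a,d)_p=a(\phi_p)+d(\phi_p)a(\tau_p)$, so that $\ker\beta_p=V_p=W_p$. If $y$ is a $\Z_2$-valued cocycle for $\chi$ or for $\kappa\chi$, then \eqref{eRel} and $|p|\equiv1\bmod4$ give $y(r_p)\equiv2\beta_p(y)\bmod4$.

\subsection{Reflection principles}\label{sRefl}
Send each generator $b$ of $F$ to $1+T_b$ in the ring of noncommutative power series over $\Z_2$. For a word $I=b_1\cdots b_n$, the \emph{Magnus coefficient} $\mu(I;g)$ is the coefficient of $T_{b_1}\cdots T_{b_n}$ in $g\in\Z_2[F]$. In words we write $p$ for the letter $\tau_p$. Every $\theta$-cocycle satisfies
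\begin{equation}\label{eFox}
y(g)=\sum_by(b)\sum_{n\geq0}\ \sum_{b_1,\dots,b_n}\mu(b_1\cdots b_nb;g)\prod_{t=1}^n(\theta(b_t)-1),
\end{equation}
because the right side is a cocycle with the same values on the generators. For a set of letters $w$, we write $\mu(\{w\}I;g)$ for the sum of $\mu(I'I;g)$ over all orderings $I'$ of $w$. A class $u\in H_S$, used as a letter, stands for $\sum_{s\in\mathfrak S}u(s)s$.

Let $m\in\{k+1,k+2\}$. Fix an ideal $\dd_0$ as in \eqref{eFam}, disjoint finite sets $X_1,\dots,X_m$ of neutral primes not dividing $\dd_0$, and a marked set $\Sigma$ containing all these primes. We let $\dd=\dd_0p_1\cdots p_m$ vary with $p_i\in X_i$, and we call the $p_i$ the \emph{variables}. Let $r$ be the number of primes dividing $\dd$. We abbreviate $\tau_i=\tau_{p_i}$, $\phi_i=\phi_{p_i}$, $\psi_i=\psi_{p_i}$, $\beta_i=\beta_{p_i}$ and $a_i=a(\tau_i)$. Let $w_i$ be the set of variables other than $p_i$, and put $w_{ij}=w_i\cap w_j$.

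Let $\Omega\subseteq X_1\times\dots\times X_m$ be the set on which $\psi_i(\phi_j)=0$ for all $i,j$, and on which the symbols $\psi_i(\phi_q)=\psi_q(\phi_i)$ with $q\mid\dd_0$ take prescribed values. Describe cocycles by their values on the generators. In these coordinates, the submodules $Z_v$, the restriction maps modulo $2$ and the spaces $V$ and $W$ are constant on $\Omega$.

\begin{mydef}
A function on $\Omega$ with values in $\Z/2^{k+1}$ or $\FF_2$ is \emph{simple} if it depends on at most $m-1$ of the variables. A function is \emph{negligible} if it is determined by the values of $r^{O(1)}$ simple functions together with the numbers $\mu(I;\phi_m)\bmod2$, where $I$ runs over the words of length at most $k$ in $p_1,\dots,p_{m-1}$. For $\FF_2$-valued functions, $f\approx f'$ means that $f-f'$ is negligible.
\end{mydef}

The marking and the elements of Proposition~\ref{pRec} are chosen once for all of $\Sigma$. So if $g$ is a generator of $F_v$, or one of $r_v,\ell_v,Q_{vw}$, then $\mu(I;g)$ depends only on the variables that occur in $I$ or among the places $v,w$. This is our source of simple functions. The next lemma is an analogue of the cyclic symmetry of Milnor's link invariants \cite{Mi}.

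\begin{lemma}\label{lCyc}
Let $m=k+1$. For every $i$ and every ordering $I$ of $w_i$, the function $\mu(I;\phi_i)\bmod2$ is negligible.
\end{lemma}

\begin{proof}
This holds by definition for $i=m$. So it suffices to prove, for any ordering $q_1,\dots,q_m$ of the variables, that
\begin{equation}\label{eCyc}
\mu(q_2\cdots q_m;\phi_{q_1})+\mu(q_1\cdots q_{m-1};\phi_{q_m})\approx0.
\end{equation}
Work modulo $2$, modulo all letters other than the $q_t$, and modulo words with a repeated letter. Then $r_v=1$ unless $v\in S$ or $v$ is a variable, and no $r_v$ has a linear term.

For $v\in S$, the element $r_v-1$ is a power series of order at least $2$ in the elements $g-1$, with $g$ a generator of $F_v$. Its coefficients are therefore polynomials in simple functions. For a variable $q$ we have
\[
r_q-1=\big((\phi_q-1)T_q+T_q(\phi_q-1)\big)\phi_q^{-1}\tau_q^{-1}.
\]
Only words containing $q$ occur here, so the coefficients of length less than $m$ are simple. It also follows that the coefficients of $q_1\cdots q_m$ in all the $r_v$ add up to the left side of \eqref{eCyc}, up to a negligible function.

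Now extract the coefficient of $q_1\cdots q_m$ from $\prod_j(1+g_j(r_{v_j}-1)g_j^{-1})=1$. The terms in which the whole word comes from one factor $r_{v_j}-1$ give the sum just considered, since each $v$ occurs an odd number of times. Group the other terms according to the subwords taken from factors $r_v-1$ and the corresponding places $v$. There are $O(1)$ groups. Each is a product of simple coefficients of the $r_v$ with one sum of products of coefficients of the $g_j^{\pm1}$. That sum depends only on the remaining letters and on the places $v$. It is simple, because each subword has at least two letters, and its place is one of these letters or lies in $S$. This proves \eqref{eCyc}.
\end{proof}

\begin{theorem}\label{tRefl}
On $\Omega$ we can write $M\equiv M_0+2^kM'\bmod2^{k+1}$ with $M_0$ negligible. For $a\in W$ and $b\in V$, the function $\Theta(a,b):=aM'b\in\FF_2$ satisfies the following.
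\begin{enumerate}
\item If $m=k+2$, then $\Theta(a,b)\approx\sum_{i\neq j}a_ib_j\,\mu(\{w_{ij}\}p_j;\phi_i)$.
\item If $m=k+1$ and $u\in U$, then $\Theta(u,b)\approx\sum_ib_i\,\mu(\{w_i\}u;\phi_i)$.
\item If $m=k+1$, then
\[
\Theta(b,b)\approx\sum_{j<i}b_ib_j\,\mu(\{w_{ij},\iota\}p_j;\phi_i)+\sum_ib_is_i.
\]
Here $s_i\approx0$ if $k\geq2$, while $s_i\approx\mu(p_jp_j;\phi_i)+\mu(p_j\iota;\phi_i)$ if $k=1$ and $\{i,j\}=\{1,2\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Say that $f:\Omega\to\Z_2$ has \emph{leading term} $[f]:\Omega\to\FF_2$ if $f-2^k[f]$ is negligible modulo $2^{k+1}$. Leading terms are unique up to $\approx$. As $k\geq1$, they satisfy
\[
[f+g]\approx[f]+[g],\qquad[fg]\approx[f]g+f[g].
\]

\emph{Step 1: leading terms of cocycles.} Let $y$ be the cocycle for $\theta\in\{\chi,\kappa\chi\}$ that equals $1$ on one generator $b\in\mathfrak S\cup\{\tau_p:p\mid\dd\}$ and $0$ on all others. Let $g$ be a generator of $F_v$ with $v\in\Sigma_L$. If $g=\tau_v$, then $y(g)$ is constant. Otherwise, group the terms of \eqref{eFox} by the set of variables that occur among $b_1,\dots,b_n,b,v$. Each group is simple, except the one in which all the variables occur. The terms with a given $n$ are divisible by $2^n$.

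If $m=k+2$, the exceptional group vanishes modulo $2^{k+1}$ unless $b=\tau_j$ and $g=\phi_i$ with $i\neq j$. In that case $[y(g)]=\mu(\{w_{ij}\}p_j;\phi_i)$. This proves (i).

From now on let $m=k+1$. There are three possibilities.
\begin{itemize}
\item No variable occurs among $b,v$. Then $[y(g)]=0$.
\item Only $p_i$ occurs. Then $[y(g)]=\mu(\{w_i\}b;g)$ for both choices of $\theta$.
\item We have $b=\tau_j$ and $g=\phi_i$ with $i\neq j$. The exceptional group is $(-2)^{k-1}\mu(\{w_{ij}\}p_j;\phi_i)$ plus terms with $n\geq k$. It is negligible modulo $2^k$ by Lemma~\ref{lCyc}, so a leading term exists. We have $\kappa(\tau_p)=1$, and $\kappa(s)\equiv1+2\iota(s)\bmod4$ for $s\in\mathfrak S$. Hence the leading terms for $\kappa\chi$ and for $\chi$ differ by
\[
\eta_{ij}:=\mu(\{w_{ij},\iota\}p_j;\phi_i).
\]
\end{itemize}
This gives the decomposition of $M$. The same count shows that $4\chi(Q_{vw})$ is negligible. So is $2y(\ell_v)$, unless $b=\tau_j$ and $v=p_i$ with $i\neq j$. In that case its leading term is $\ell_{ij}:=\mu(\{w_{ij}\}p_j;\ell_{p_i})$, for both choices of $\theta$.

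\emph{Step 2: symmetry.} Lift $b\in Y/2Y$ to a $\chi$-cocycle $y$ with constant coordinates. Let $[b]_v\in\Hom(F_v,\FF_2)$ take the value $[y(g)]$ on each generator $g$. Then
\[
\Theta(a,b)=\sum_{v\in\Sigma_L}(a,[b]_v)_v,
\]
and we use this formula to define $\Theta$ for all $a,b\in Y/2Y$. Put
\[
\Theta'(a,b):=\Theta(a,b)+\sum_{i\neq j}\ell_{ij}a_j\beta_i(b).
\]
Note that $\Theta'(a,b)=\Theta(a,b)$ if $b\in W$ or if all $a_j$ vanish.

Lift $a$ to a $\kappa\chi$-cocycle $x$ with constant coordinates, and take leading terms in \eqref{eRec} with $A=\Z/2^{k+1}$. The first sum gives $\Theta(a,b)+\Theta(b,a)+\sum_{i\neq j}b_ia_j\eta_{ij}$. Next, $y(r_v)/2$ is a $\Z_2$-linear combination of the values of $y$ on the generators of $F_v$, with simple coefficients, so it has a leading term. The same holds for $x$. Writing $x(\ell_v)y(r_v)=2x(\ell_v)\cdot\frac12y(r_v)$, we see that the second sum gives $\sum_{i\neq j}\ell_{ij}(a_j\beta_i(b)+b_j\beta_i(a))$. The third sum gives $0$, since $4\chi(Q_{vw})$ is even and negligible. Therefore
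\begin{equation}\label{eSym}
\Theta'(a,b)+\Theta'(b,a)\approx\sum_{i\neq j}b_ia_j\eta_{ij}.
\end{equation}
For $u\in U$ and any $b\in Y/2Y$, this and Step 1 yield
\begin{equation}\label{eUnit}
\Theta(u,b)\approx\Theta(b,u)\approx\sum_ib_i\,\mu(\{w_i\}u;\phi_i),
\end{equation}
which proves (ii).

For $b\in V$ write $b=b'+\sum_ib_i\psi_i$. Step 1 gives $\Theta'(b',b')\approx0$, so \eqref{eSym} implies
\[
\Theta(b,b)=\Theta'(b,b)\approx\sum_{j<i}b_ib_j\eta_{ij}+\sum_ib_i\Theta'(\psi_i,\psi_i).
\]
The character $\psi_i$ is locally trivial at $S$ and at the other variables. At the primes dividing $\dd_0$, both $\psi_i$ and $[\psi_i]_v$ are unramified. Hence $\Theta'(\psi_i,\psi_i)\approx s_i:=\mu(\{w_i\}p_i;\phi_i)$.

\emph{Step 3: the terms $s_i$.} Fix $i$ and write $w_i=\{q_1,\dots,q_k\}$. We apply Proposition~\ref{pRec} again, now over
\[
A=\FF_2[\epsilon_1,\dots,\epsilon_k]/(\epsilon_1^3,\epsilon_2^2,\dots,\epsilon_k^2).
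\]
Let $\mathfrak m$ be its maximal ideal and put $\epsilon=\epsilon_1\cdots\epsilon_k$. We write $f_{\mathbf m}$ for the coefficient of a monomial $\mathbf m$ in $f\in A$. The involution $1+\epsilon_l\mapsto(1+\epsilon_l)^{-1}$, denoted by a bar, sends $\epsilon_1$ to $\epsilon_1+\epsilon_1^2$ and fixes the other $\epsilon_l$. Hence
\begin{equation}\label{eBar}
(f+\bar f)_{\epsilon_1\epsilon}=f_\epsilon.
\end{equation}

Let $\theta(\tau_{q_l})=1+\epsilon_l$, and let $\theta=1$ on the other generators. The variables are neutral and we are on $\Omega$, so $\theta$ takes values in $\{1,1+\epsilon_1^2\}$ on each $\phi_j$ and on $F_v$ for $v\in S$. It follows that $\theta$ kills every $r_v$. We have $\theta(\phi_i)=1+\nu\epsilon_1^2$ with $\nu=\mu(q_1q_1;\phi_i)$.

Let $y$ be the $\theta$-cocycle that equals $1$ on $\tau_i$ and $0$ on the other generators, and let $x=\bar y$. Only $S$ and the variables contribute to \eqref{eRec}. From \eqref{eFox}, \eqref{eRel} and Lemma~\ref{lCyc} we obtain the following facts.
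\begin{itemize}
\item We have $y(\phi_i)_\epsilon=s_i$. If $g=\phi_{q_l}$ or $g\in F_v$ with $v\in S$, then $y(g)\in\mathfrak m$.
\item If $g$ is a generator of some $F_v$, the coefficients of $x(g)$ and $y(g)$ of degree at most $k-1$ are negligible.
\item We have $y(r_{p_i})=\nu\epsilon_1^2$ and $y(r_{q_l})=\epsilon_ly(\phi_{q_l})$. For $v\in S$, the element $y(r_v)$ is a combination of the $\epsilon_1^2y(g)$, with $g$ a generator of $F_v$ and with coefficients depending only on $q_1$. In all cases $y(r_v)\in\mathfrak m^2$.
\end{itemize}
We compute the coefficient of the monomial $\epsilon_1\epsilon$, of degree $k+1$, in each term of \eqref{eRec}.

The third sum contributes only if $k\geq3$. It involves coefficients of $\theta(Q_{vw})$ of degree at most $k-3$, which are simple, and coefficients of $x(r_v)$ and $y(r_w)$ of degree at most $k-1$. So it is negligible.

By \eqref{eBar}, the second sum contributes $\sum_v(x(\ell_v)y(r_v))_\epsilon$. Only the places $v=q_l$ survive. They give products $x(\ell_{q_l})_{\mathbf m}\,y(\phi_{q_l})_{\mathbf m'}$ with $\mathbf m\mathbf m'=\epsilon/\epsilon_l$ and $\mathbf m'\neq1$. The first factor is simple and the second is negligible.

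For $v=q_l$, the term $\omega_v(x,y)$ is the product of $x(\phi_{q_l})$, $y(\phi_{q_l})$ and an element of $\mathfrak m$ that does not depend on $p_i$. All three factors lie in $\mathfrak m$, so the contribution is negligible.

For $v\in S$, the form $\omega_v$ is the Hilbert symbol plus $\epsilon_1^2$ times a form depending only on $q_1$. Let $y_{\mathbf m}\in\Hom(F_v,\FF_2)$ take the value $y(g)_{\mathbf m}$ on each generator $g$. The contribution is $\sum_{\mathbf m\mathbf m'=\epsilon_1\epsilon}(y_{\mathbf m},y_{\mathbf m'})_v$, plus products of two coefficients of $y$ of positive degrees adding up to at most $k$. These products are negligible. The Hilbert symbol is symmetric, so the sum vanishes for $k\geq2$. For $k=1$ it equals $(y_{\epsilon_1},y_{\epsilon_1})_v=(\iota,[\psi_i]_v)_v$.

Finally let $v=p_i$. The matrix of $\tau_i^{-|p_i|}$ has all entries above the diagonal equal to $1$. So \eqref{eConj} gives $\omega_v(x,y)=h+\bar h+\nu\epsilon_1^2$ with $h=\bar\theta(\phi_i)y(\phi_i)$. By \eqref{eBar} this contributes $s_i$ if $k\geq2$, and $s_i+\nu$ if $k=1$.

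We conclude that $s_i\approx0$ for $k\geq2$. The class $\iota$ is locally trivial at every prime dividing $\dd$, so for $k=1$ we get $s_i\approx\nu+\Theta(\iota,\psi_i)$. Now \eqref{eUnit} finishes the proof.
\end{proof}

\section{Two combinatorial results}
The first is the standard box norm inequality. It follows by applying the Cauchy--Schwarz inequality once for each $a$, which removes $f_a$ and doubles the $a$-th variable.

\begin{lemma}\label{lBox}
Let $f,f_1,\dots,f_m$ be functions from a finite product $X_1\times\dots\times X_m$ to $[-1,1]$, where $f_a$ does not depend on the $a$-th coordinate. Then
\[
\big|\EE\,ff_1\cdots f_m\big|^{2^m}\leq\mathop{\EE}_{\mathbf p^0,\mathbf p^1\in X_1\times\dots\times X_{m-1}}\Big|\mathop{\EE}_{p\in X_m}\prod_{\mathbf e\in\{0,1\}^{m-1}}f(\mathbf p^{\mathbf e},p)\Big|^2,
\]
where $\mathbf p^{\mathbf e}=(p_1^{e_1},\dots,p_{m-1}^{e_{m-1}})$.
\end{lemma}

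For the second, let $I$ be a set of size $r-1$ with disjoint subsets $P,J_1,J_2$, and put $J=J_1\cup J_2$. Assume that $|J_1|,|J_2|\gg r$ and $|J|\geq4|P|$. Let $\FF_2^J\subseteq B\subseteq C\subseteq\FF_2^I$ be subspaces of codimension $O(1)$ in the case of $B$ and $C$, with $\dim C-\dim B=e$. Let $\varphi_0:C\times B\to\FF_2$ be a pairing that is symmetric on $B\times B$. Let $\LL$ be uniformly random among the symmetric $I\times I$ matrices over $\FF_2$ with a prescribed $P\times P$ block. Put
\[
\varphi(x,y):=\varphi_0(x,y)+x^T\LL y,
\]
and let $C_\varphi$ and $B_\varphi$ be the left and right kernels of $\varphi$. The Markov chain in the next proof appears in \cite{CKMP} for $e=0$.

\begin{lemma}\label{lRandom}
As $r\to\infty$, the following hold uniformly in the data.
\begin{enumerate}
\item The probability that $\dim B_\varphi=n$ tends to $\pi_e(n)$.
\item Fix $m\geq2$. With probability $1-o(1)$, for all linear forms $t_1,\dots,t_m$ on $C_\varphi$ there are distinct $j_1,\dots,j_{m-1}\in J_1$ and $j_m\in J_2$ such that the $j_a$-th coordinate restricts to $t_a$ on $C_\varphi$, and $\LL_{j_aj_b}=0$ for all $a\neq b$.
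\end{enumerate}
\end{lemma}

\begin{proof}
If $y$ has a nonzero coordinate outside $P$, then $\LL y$ is uniformly distributed.

(i) First restrict $\varphi$ to the vectors that vanish on $J$. By the preceding remark, the expected number of vectors in the right kernel that also vanish on $P$ is at most $2$. So the right kernel has expected size at most $2^{|P|+1}$.

Now add the coordinates in $J$ one at a time. At each stage the right kernel, of dimension $n$ say, lies in the left kernel, which has dimension $n+e$. The new column is a uniformly random linear form $f$, the new row is a restriction of $f$, and the new diagonal entry is an independent uniform bit. If $f$ is nonzero on the right kernel, then $n$ drops by one. If $f$ vanishes on the left kernel, then $n$ rises by one for exactly one value of the diagonal entry. In all other cases $n$ is unchanged. We get a Markov chain that moves down with probability $1-2^{-n}$ and up with probability $2^{-n-e-1}$.

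This chain is irreducible and aperiodic, and $\pi_e$ satisfies detailed balance. One step replaces $\EE\,2^n$ by at most $1+\frac12\EE\,2^n$. So $\EE\,2^n=O(1)$ after $|J|/2$ steps, and the remaining steps give convergence to $\pi_e$.

(ii) By (i) we may assume that $\dim C_\varphi$ is bounded. A nonzero vector supported on $P$ lies in $C_\varphi$ with probability at most $2^{-|J|}$, and $2^{|P|-|J|}=o(1)$. Any other nonzero vector lies in $C_\varphi$ with probability $O(2^{-r})$. By Hoeffding's inequality, all but $o(2^r)$ vectors have weight within $r^{2/3}$ of $|J_a|/2$ on $J_a$, for $a=1,2$. So with probability $1-o(1)$ this holds for every nonzero vector in $C_\varphi$. By Fourier inversion, each linear form on $C_\varphi$ is then the restriction of $\gg r$ coordinates in each of $J_1$ and $J_2$.

Let $q\asymp r$ be a sufficiently small prime number. It remains to show that, with probability $1-o(1)$, any $m$ disjoint subsets of $J$ of size $q$ have a transversal on which the off-diagonal entries of $\LL$ vanish. Identify each subset with $\Z/q$. Any two of the $q^2$ transversals $(\alpha+a\alpha')_{1\leq a\leq m}$ share at most one index, so they give independent events. The probability of failure is thus $\exp(-cr^2)$ for some $c>0$, while there are at most $2^{mr}$ choices of the subsets.
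\end{proof}

\section{Prime divisors}
Let $N$ be large and put $T=\log\log N$, $\delta=1/(1000|\Gamma|)$ and $z=\exp((\log N)^\delta)$. From now on $c$ denotes a small positive constant that may change from line to line. Partition $(z,\infty)$ into intervals $(t,t+t(\log N)^{-2}]$.

\begin{mydef}
A \emph{box} is a product $X=X_1\times\dots\times X_r$ of disjoint sets of admissible primes. Each $X_i$ is either a single prime of norm $N_i\leq z$ and Frobenius $\sigma_i$, or the set of all primes with a given Frobenius $\sigma_i\in\Gamma_U$ and with norm in the interval starting at $N_i$. We require that no interval is used twice and that $\sum_i\sigma_i=\sigma_0$.
\end{mydef}

We disregard the order of the factors and view boxes as disjoint subsets of $\DD$. The factors of the second kind satisfy $|X_i|\gg N_i(\log N)^{-3}$, by the prime ideal theorem in a fixed field. Put
\begin{align*}
P&=\{i:\log\log N_i\leq4\delta T\},\\
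J_1&=\{i:\sigma_i=0,\ T/10<\log\log N_i\leq T/5\},\\
J_2&=\{i:\sigma_i=0,\ 4T/5<\log\log N_i\leq9T/10\}.
\end{align*}
Let $Q=\exp((\log N)^{2\delta})$. By the Landau--Page theorem, at most one quadratic character of $K$ with conductor of norm at most $Q$ has a real zero in $[1-c/\log Q,1]$. If it exists, let $\mathfrak q$ be the part of its conductor prime to $S$. A fixed $L$-function has no zeros near $1$, so $|\mathfrak q|\to\infty$ with $N$.

\begin{mydef}
A box is \emph{nice} if all its elements have norm at most $N$ and
\begin{enumerate}
\item $r\leq2T$, $|P|\leq5\delta T$ and $|J_1|,|J_2|\geq50\delta T$;
\item every element of $\Gamma_U$ occurs among the $\sigma_i$, and some index $i_0$ lies outside $P\cup J_1\cup J_2$;
\item $\mathfrak q$, if it exists, does not divide the product of the primes of norm at most $z$ in the box.
\end{enumerate}
\end{mydef}

\begin{prop}\label{pBoxes}
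As $N\to\infty$, the proportion of $\dd\in\DD$ with $|\dd|\leq N$ that lie in a nice box tends to $1$.
\end{prop}

\begin{proof}
The Selberg--Delange method \cite[Chapter II.5]{Te}, applied to the characters of $\Gamma_U$, shows that the number of $\dd$ is $\asymp N(\log N)^{1/|U|-1}$. For a multiplicative function $f$ supported on squarefree ideals, with $0\leq f(p)\leq2$, we have the upper bound \cite[Section III.3.5]{Te}
\[
\sum_{|\dd|\leq N}f(\dd)\ll\frac N{\log N}\exp\Big(\sum_{|p|\leq N}\frac{f(p)}{|p|}\Big).
\]
Consider a set of admissible primes of norm at most $N$ with reciprocal sum $h\to\infty$. Take $f(p)=1\pm\epsilon$ on this set, $f(p)=1$ on the other admissible primes and $f(p)=0$ elsewhere. It follows that almost all $\dd$ have $(1+o(1))h$ prime factors in the set. This gives (i) and (ii). The same bound shows that the proportion of $\dd$ divisible by $\mathfrak q$ is $O(1/|\mathfrak q|)$.

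The number of ideals of norm at most $N$ with two prime factors in the same interval is $O(NT(\log N)^{-2})$. If a box with $r\leq2T$ has elements on both sides of $N$, then its elements have norm $N+O(NT(\log N)^{-2})$, and there are $O(NT(\log N)^{-2})$ such ideals. Both quantities are $o(N/\log N)$.
\end{proof}

\section{Equidistribution of Legendre symbols and Magnus coefficients}
We use two standard analytic facts \cite[Chapter 5]{IK}. First, the zeta function of a field of bounded degree and discriminant $\Delta$ has at most one zero in the region $\Re s\geq1-c/\log(|\Delta|(|\Im s|+3))$, and such a zero is real and simple. Second, let $\psi$ be a character of a Galois group over $K$ of bounded order. Suppose that $L(s,\psi)$ is an entire Hecke $L$-function of conductor $q$, with no zeros in the corresponding region. Then
\begin{equation}\label{ePNT}
\sum_{|p|\leq t}\psi(\mathrm{Frob}_p)\ll t(\log qt)^4\exp\Big(\frac{-c\log t}{\sqrt{\log t}+\log q}\Big).
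\end{equation}

\subsection{Legendre symbol matrices}
\begin{lemma}\label{lBil}
Let $t\leq t'$. Let $p$ and $q$ run over disjoint sets of admissible primes of norms at most $t$ and $t'$ respectively. For all coefficients with $|\alpha_p|,|\alpha'_q|\leq1$ we have
\[
\sum_{p,q}\alpha_p\alpha'_q(-1)^{\psi_p(\phi_q)}\ll t^{1-c}t'.
\]
\end{lemma}

\begin{proof}
View $(-1)^{\psi_p}$ as a character $\Psi_p$ of the ideals prime to $S$. For $p\neq p'$, Landau's bound for sums of Hecke characters gives $\sum_{|\mathfrak a|\leq x}\Psi_p\Psi_{p'}(\mathfrak a)\ll t^{O(1)}x^{1-c}$. Apply H\"older's inequality with exponent $l$ to the sum over $p$, expand the $l$-th power, and apply the Cauchy--Schwarz inequality to the sum over $\mathfrak a=q_1\cdots q_l$. The $2l$-th power of the sum in the lemma is then
\[
\ll_l t^{2l-2}t'^{\,l}\sum_{p,p'}\Big|\sum_{|\mathfrak a|\leq t'^{\,l}}\Psi_p\Psi_{p'}(\mathfrak a)\Big|\ll t^{2l-2}t'^{\,2l}\big(t+t^{O(1)}t'^{-cl}\big).
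\]
Take $l$ sufficiently large.
\end{proof}

Let $X$ be a nice box. For $(p_1,\dots,p_r)\in X$ put $\xi_{ij}=\psi_{p_j}(\phi_{p_i})$ and $\xi=(\xi_{ij})_{i<j}$. By Hilbert reciprocity, $\xi_{ij}+\xi_{ji}$ is constant on $X$. Identify $H_{\Sigma_L}$ with $H_S\oplus\FF_2^r$ by means of the $\psi_{p_i}$. The projection to $\FF_2^r$ is the vector of valuations, which we denote by $\val$. In these coordinates $V$ and $W$ depend only on $\xi$.

Let $V^\circ$ and $W^\circ$ be the subspaces on which $\val_{i_0}$ vanishes, and define $V_k^\circ$ and $W_k^\circ$ in the same way. Then $V_k=V_k^\circ\oplus\langle d\rangle$, $W_k=W_k^\circ\oplus\langle d+\iota\rangle$, and $U\oplus V^\circ\subseteq W^\circ$. The \emph{type} of an index $j$ is the linear form $\val_j$ on $W^\circ/U$.

\begin{prop}\label{pFirst}
For every element of a nice box we have $W\cap H_S=U$. Uniformly in the box, the following hold as $N\to\infty$.
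\begin{enumerate}
\item The proportion of elements with $\dim V^\circ=n$ is $\pi_e(n)+o(1)$.
\item Fix $m\geq2$. For a proportion $1-o(1)$ of the elements, any $m$ linear forms on $W^\circ/U$ are the types of distinct indices $j_1,\dots,j_{m-1}\in J_1$ and $j_m\in J_2$ with $\xi_{j_aj_b}=0$ for all $a\neq b$.
\end{enumerate}
\end{prop}

\begin{proof}
An element of $W\cap H_S$ vanishes on every $\sigma_i$. So it vanishes on $\Gamma_U$ and lies in $U$.

We next find the distribution of $\xi$. Consider a linear form in $\xi$ that involves a pair not contained in $P$, and average the corresponding sign over $X$. If the form involves a pair of factors that are both of the second kind, fix the other coordinates and apply Lemma~\ref{lBil}. Otherwise some $j\notin P$ occurs, and it is paired only with primes of norm at most $z$. Sum over $p_j$, detecting the condition on its Frobenius with characters in $H_S$. The characters that arise are nontrivial, have conductor of norm at most $Q$, and are not exceptional, so \eqref{ePNT} applies. In both cases the average is $O(\exp(-(\log N)^c))$.

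There are at most $2^{r^2}$ linear forms. So, up to an error $o(1)$ in total variation, the $\xi_{ij}$ with $i<j$ and $\{i,j\}\not\subseteq P$ are independent uniform bits, independent of the remaining entries.

Let $\tilde B\subseteq\tilde C\subseteq H_S\oplus\FF_2^r$ be cut out by the conditions $V_v$ and $W_v$, respectively, at the places $v\in S$. These spaces are constant on $X$, have codimension $O(1)$, and contain $\psi_{p_j}$ for $j\in J_1\cup J_2$. The groups $V$ and $W$ are the kernels of $\beta=(\beta_{p_i})_i$ on $\tilde B$ and $\tilde C$. For $a\in\tilde C$ and $b\in\tilde B$, Hilbert reciprocity gives
\[
\val(a)\cdot\beta(b)=\beta(a)\cdot\val(b).
\]
This defines a pairing $\varphi$ on $\val(\tilde C)\times\val(\tilde B)$ that is symmetric on $\val(\tilde B)$.

View a vector in $\FF_2^r$ as a tuple of unramified classes at the $p_i$. By \eqref{eLag}, it is orthogonal to $\val(\tilde C)$ if and only if it equals $\beta(b)$ for some $b\in\tilde B\cap H_S$. Hence the right kernel of $\varphi$ is $\val(V)$. In the same way the left kernel is $\val(W)$. Since $U\cap V=0$, these kernels are isomorphic to $V$ and $W/U$. Their dimensions differ by $\rho-\dim U=e$, and therefore so do those of $\val(\tilde B)$ and $\val(\tilde C)$.

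Finally, by \eqref{eFam} we have
\[
\varphi(x,y)=\varphi_0(x,y)+\sum_{i<j}\xi_{ij}(x_i+x_j)(y_i+y_j)
\]
with $\varphi_0$ constant on $X$. Both kernels contain $(1,\dots,1)$. Restrict to the vectors with vanishing $i_0$-th coordinate, so that the kernels become $V^\circ$ and $W^\circ/U$. The sum is then $x^T\LL y$, where $\LL$ is symmetric with $\LL_{ij}=\xi_{ij}$ for $i<j$. The symbol between $p_i$ and $p_{i_0}$ occurs in $\LL_{ii}$ and in no other entry, so the diagonal is independent and uniform as well. Condition on the $P\times P$ block and apply Lemma~\ref{lRandom}.
\end{proof}

\subsection{Magnus coefficients}
Let $m\in\{k+1,k+2\}$, and consider formal words in the letters $\mathfrak S\cup\{p_1,\dots,p_{m-1}\}$.

\begin{mydef}
Let $\Phi(p_1,\dots,p_{m-1};g)$ be a sum of coefficients $\mu(I;g)\bmod2$ with $1\leq|I|\leq k+1$. We call $\Phi$ \emph{oscillating} if each word of length $k+1$ in it contains all of $p_1,\dots,p_{m-1}$, and if there is a group word $\gamma$ in the letters such that $\Phi(\gamma)=1$ and $\mu(I;\gamma)\equiv0\bmod2$ whenever $1\leq|I|\leq k$.
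\end{mydef}

\begin{prop}\label{pMagnus}
Fix $k_0$. Let $X$ be a nice box and put $\Sigma=S\cup\bigcup_iX_i$. There is a marking of $\Sigma$ with the following property. Let $k\leq k_0$, let $j_1,\dots,j_{m-1}\in J_1$ be distinct, let $j_m\in J_2$, and let $\Phi$ be oscillating. Then
\[
\mathop{\EE}_{p_a\in X_{j_a}}(-1)^{\Phi(p_1,\dots,p_{m-1};\phi_{p_m})}f_1\cdots f_m\ll\exp(-(\log N)^c)
\]
for all functions $f_a$ as in Lemma~\ref{lBox}.
\end{prop}

\begin{proof}
Conjugate the decomposition groups at the primes in $\Sigma\setminus S$ by independent Haar-random elements of $G$. Then choose the lifts $\phi_p\in F$ independently, each according to Haar measure on its coset of $R$. There are $r^{O(1)}$ choices of $k$, of the indices and of $\Phi$. By Markov's inequality it suffices to bound, for each choice, the expectation of the right side of Lemma~\ref{lBox}. The pairs with $p_a^0=p_a^1$ for some $a$ contribute $O(1/\min_a|X_{j_a}|)$, which is acceptable.

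Fix any other pair $\mathbf p^0,\mathbf p^1$, and condition on the decomposition groups at its $2m-2$ primes. Let $\bar F$ be the quotient of $F$ obtained by killing $\tau_q$ for all other primes $q$, and then killing the elements whose Magnus coefficients of lengths $1,\dots,k+1$ are all even. Let $\bar G$ be the corresponding quotient of $G$. It is the Galois group of a $2$-extension $K'/K$ of bounded degree, ramified only at $S$ and at these $2m-2$ primes. Hence $\log|\Delta_{K'}|\ll(\log N)^{1/5}$.

Put $h(g)=(-1)^{\sum_{\mathbf e}\Phi(\mathbf p^{\mathbf e};g)}$ for $g\in\bar F$, and evaluate the word $\gamma$ at $\mathbf p^0$. Then $\gamma$ is central in $\bar F$ and lies in its Frattini subgroup. For $1\leq|I|\leq k+1$ we have $\mu(I;g\gamma)\equiv\mu(I;g)+\mu(I;\gamma)\bmod2$. If $\mathbf e\neq0$, then each word of length $k+1$ in $\Phi(\mathbf p^{\mathbf e};\cdot)$ contains a letter that is absent from $\gamma$. Therefore $h(g\gamma)=-h(g)$.

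For $\sigma\in\bar G$ let $\tilde h(\sigma)$ be the average of $h$ over the preimage of the conjugacy class of $\sigma$. The variables $h(\phi_p)$ with $p\in X_{j_m}$ are independent, with means $\tilde h(\mathrm{Frob}_p)$. So the expectation of $|\EE_p\,h(\phi_p)|^2$ is at most
\[
\Big|\mathop{\EE}_{p\in X_{j_m}}\tilde h(\mathrm{Frob}_p)\Big|^2+\frac1{|X_{j_m}|}.
\]
Multiply $\tilde h$ by the indicator function of the kernel of $\bar G\to\Gamma$, to detect neutral primes. The resulting class function changes sign under multiplication by $\gamma$. It is therefore orthogonal to the linear characters of order at most $2$.

Let $\psi$ be any other irreducible character of $\bar G$. Since $2$-groups are monomial, every nontrivial factor in $\zeta_{K'}(s)=\prod_{\psi'}L(s,\psi')^{\psi'(1)}$ is an entire Hecke $L$-function. Either $\psi(1)\geq2$ or $\psi\neq\bar\psi$, so a zero of $L(s,\psi)$ in $(0,1)$ is a multiple zero of $\zeta_{K'}$. Thus $L(s,\psi)$ has no exceptional zero. As $\log N_{j_m}\geq(\log N)^{4/5}$, the bound \eqref{ePNT} shows that the average of $\tilde h(\mathrm{Frob}_p)$ is $O(\exp(-(\log N)^c))$.
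\end{proof}

\section{Proof of main theorems}
Fix $k_0$, a nice box $X$, and a marking as in Proposition~\ref{pMagnus}. Call $\xi$ \emph{generic} if the conclusion of Proposition~\ref{pFirst}(ii) holds for all $2\leq m\leq k_0+2$. For a sequence $\mathbf h$ of $k-1$ pairings, let $X(\xi,\mathbf h)$ be the set of elements of $X$ with matrix $\xi$ whose first $k-1$ Artin pairings are $\mathbf h$. The spaces $W_k^\circ$ and $V_k^\circ$ are constant on this set. For $\mathbf c\in W_k^\circ\otimes V_k^\circ$, write $\langle\mathbf c\rangle_k$ for the value of the $k$-th pairing on $\mathbf c$.

\begin{prop}\label{pMain}
Let $k\leq k_0$, let $\xi$ be generic, and let $\mathbf c\neq0$. Then
\[
\sum_{\dd\in X(\xi,\mathbf h)}(-1)^{\langle\mathbf c\rangle_k}\ll|X|\exp(-(\log N)^c).
\]
\end{prop}

\begin{proof}[Proof that Proposition~\ref{pMain} implies Theorem~\ref{Thm2}]
By Proposition~\ref{pBoxes} it suffices to work uniformly in a nice box. By Proposition~\ref{pFirst}, almost all elements have generic $\xi$, and $n=\dim V^\circ$ has limiting distribution $\pi_e$. Fix $n$. For each $\xi$, identify $V^\circ$ with $\FF_2^n$, and identify $W^\circ$ with $\FF_2^{n+\rho}$ compatibly with the embeddings of $U$.

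There are at most $2^{r^2}=\exp(O(T^2))$ matrices $\xi$, so we may sum the bound of Proposition~\ref{pMain} over all of them. Apply Fourier inversion for $k=1,\dots,k_0$ in turn. We find that, up to an error $o(1)$ in total variation, each pairing $W_k^\circ\times V_k^\circ\to\FF_2$ is uniformly distributed given $\xi$ and the earlier pairings.

The pairings attached to the matrix $2\mathbf A$ have exactly this distribution. Indeed, the binary digit of $2\mathbf A$ at $2^k$ is a uniform matrix over $\FF_2$. It does not affect the earlier pairings, and it is added to the $k$-th one.

If $V_{k_0}^\circ=0$, then these pairings determine $\mathcal A(L)$, and $W_{k_0}=\Lambda$. In that case Lemma~\ref{lUnits} and $W\cap H_S=U$ give $\mathcal N(L)=U\cap W_{k_0}^\circ$. The pair in Theorem~\ref{Thm2} is obtained from the pairings of $2\mathbf A$ by the same rules. Almost surely $\mathbf A$ has rank $n$, so the probability that $V_{k_0}^\circ\neq0$ tends to zero as $k_0\to\infty$. This proves the first assertion. The second follows because the reduction of the left kernel of $\mathbf A$ is a uniformly random $\rho$-dimensional subspace of $\FF_2^{n+\rho}$, by the invariance of Haar measure under $\mathrm{GL}_{n+\rho}(\Z_2)$.
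\end{proof}

\begin{proof}[Proof that Theorem~\ref{Thm2} implies Theorem~\ref{Thm1}]
Take $U=\langle\iota\rangle$, and split $\DD_K$ according to the completions at $2\infty$. Suppose that $(*)$ fails for one of the pieces. Then $\iota$ lies in both $V_v$ and $W_v$ for every $v\mid2\infty$, so $(\iota,\iota)_v=0$ at these places. This symbol also vanishes at all odd places. So $-1$ is a sum of two squares in $K$, contrary to assumption. Theorem~\ref{Thm2} therefore applies to every piece, with $e=\rho-1$ and $j=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pMain}]
We will choose $m\in\{k+1,k+2\}$ and linear forms $t_1,\dots,t_m$ on $W^\circ/U$. Since $\xi$ is generic, they are the types of indices $j_1,\dots,j_m$ as in Proposition~\ref{pFirst}(ii). Fix all other coordinates of the box, and rename the primes in $X_{j_1},\dots,X_{j_m}$ as $p_1,\dots,p_m$. The set of tuples with matrix $\xi$ is either empty or a set $\Omega$ as in Section~\ref{sRefl}.

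Write $M\equiv M_0+2^kM'$ as in Theorem~\ref{tRefl}. The first $k-1$ pairings are determined by $M\bmod2^k$, so they are negligible. Where they equal $\mathbf h$, we can choose lifts $\lambda$ and $y$ of given classes $a\in W_k$ and $b\in V_k$ as functions of $M_0$. Then
\[
\langle a,b\rangle_k=2^{-k}\lambda M_0y+\Theta(a,b).
\]
So $\langle\mathbf c\rangle_k$ differs from $\Theta(\mathbf c)$ by a negligible function there. We claim that the types can be chosen so that
\begin{equation}\label{eGoal}
\Theta(\mathbf c)\approx\Phi(p_1,\dots,p_{m-1};\phi_m)\quad\text{with $\Phi$ oscillating.}
\end{equation}

We use the following observation. For distinct generators $b_1,\dots,b_{k+1}$, consider the commutator $[b_1,[b_2,\dots,[b_k,b_{k+1}]\dots]]$. Its Magnus coefficients of lengths $1,\dots,k$ vanish. In length $k+1$ only orderings of the $b_t$ occur, and the only one that ends in $b_{k+1}$ is $b_1\cdots b_{k+1}$, with coefficient $1$.

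Regard $\mathbf c\in W^\circ\otimes V^\circ$ as a bilinear form $\mathbf c(t,t')$ on the dual of $W^\circ/U$. In each case below, the types that are not specified are zero.

\emph{Case 1: the form is not symmetric.} Take $m=k+2$, and choose types with $\mathbf c(t_m,t_{m-1})=1$ and $\mathbf c(t_{m-1},t_m)=0$. Theorem~\ref{tRefl}(i) gives
\[
\Theta(\mathbf c)\approx\mu(\{p_1,\dots,p_k\}p_{k+1};\phi_m).
\]
For $\gamma$ take the commutator of $\tau_1,\dots,\tau_{k+1}$.

In the remaining cases the form is symmetric, and we take $m=k+1$. Because $V^\circ$ embeds in $W^\circ/U$, we can write
\[
\mathbf c=\mathbf c_0+\sum_uu\otimes b_u.
\]
Here $u$ runs over a basis of $U$, the $b_u$ lie in $V^\circ$, and $\mathbf c_0\in V^\circ\otimes V^\circ$ is symmetric. Over $\FF_2$ every symmetric tensor is a sum of tensors $b\otimes b$, so parts (ii) and (iii) of Theorem~\ref{tRefl} compute $\Theta(\mathbf c)$. Put $u_t=\sum_ut(b_u)u\in U$.

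\emph{Case 2: $k=1$ and $\mathbf c(t,t)=1$ for some $t$.} Take $t_2=t$. Then
\[
\Theta(\mathbf c)\approx\mu(p_1p_1;\phi_2)+\mu(p_1\iota;\phi_2)+\mu(p_1u_t;\phi_2),
\]
and we take $\gamma=\tau_1^2$. Outside this case the terms $s_i$ never contribute, since either $k\geq2$ or their coefficients $\mathbf c(t_i,t_i)$ vanish.

\emph{Case 3: we are not in Case 2, and $u_t\neq0$ for some $t$.} Take $t_m=t$. Then
\[
\Theta(\mathbf c)\approx\mu(\{p_1,\dots,p_k\}u_t;\phi_m).
\]
Choose $s\in\mathfrak S$ with $u_t(s)=1$, and take the commutator of $\tau_1,\dots,\tau_k,s$.

\emph{Case 4: none of the above.} Now all $b_u$ vanish, so $\mathbf c_0\neq0$. Choose types with $\mathbf c(t_{m-1},t_m)=1$. Then
\[
\Theta(\mathbf c)\approx\mu(\{p_1,\dots,p_{k-1},\iota\}p_k;\phi_m).
\]
Since $\sqrt{-1}\notin K$, there is $s\in\mathfrak S$ with $\iota(s)=1$. Take the commutator of $s,\tau_1,\dots,\tau_k$. This proves \eqref{eGoal}.

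It remains to bound $\sum_\Omega f\cdot(-1)^\Phi$ for a negligible function $f$ with values in $\{0,\pm1\}$. Split the sum according to the values of the simple functions that determine $f$. This gives $\exp(r^{O(1)})$ pieces. The conditions defining $\Omega$ also omit a variable, with one exception when $m=2$, namely $\mu(p_1;\phi_2)\equiv0\bmod2$.

On each piece, expand the dependence on the numbers $\mu(I;\phi_m)\bmod2$ with $|I|\leq k$ in additive characters. This adds words of length at most $k$ to $\Phi$, which remains oscillating. Each resulting sum has the shape treated in Proposition~\ref{pMagnus}. The total is therefore
\[
\ll\exp\big(r^{O(1)}-(\log N)^c\big)\prod_{a=1}^m|X_{j_a}|.
\]
Since $r\leq2\log\log N$, summing over the fixed coordinates completes the proof.
\end{proof}

\end{document}
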